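\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{thx}{Theorem}
\renewcommand{\thethx}{\Alph{thx}}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}

\begin{document}

\title{Conformal Rigidity for Minimal Surfaces in Hyperbolic $3$-Manifolds}
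\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 53C21, Secondary 53A10, 57K32, 30F40}

\begin{abstract}
We prove an analogue of the Ahlfors--Bers uniqueness theorem for minimal surfaces: a domain with compact minimal boundary in a closed or convex cocompact hyperbolic three-manifold is determined, up to isometry, by its topology and the conformal structure of its boundary. No assumption is made on stability, curvature or incompressibility. We show that such a domain is the unique minimizer of volume among metrics with scalar curvature at least $-6$, mean convex boundary and the same conformal boundary. As an application, the conformal structure of an embedded minimal surface and the conformal structure of one end are global coordinates on the space of quasi-Fuchsian manifolds equipped with such a surface. In these coordinates the bifurcation of Uhlenbeck's Gauss equation disappears, and all the embedded minimal surfaces homotopy equivalent to a quasi-Fuchsian manifold, stable or not, are the minimizers of one function.
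\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction: Geometric Settings}

In \cite{Uhl83}, Uhlenbeck proposed to describe hyperbolic three-manifolds by means of the closed minimal surfaces they contain. This paper is about the question of which data on such a surface actually determine it, together with the manifold around it.

Let $S$ be a closed oriented surface of genus $g\ge2$ and $T_g(S)$ its Teichm\"uller space. For $\sigma\in T_g(S)$ we write $g_\sigma$ for the hyperbolic metric and $Q(\sigma)$ for the space of holomorphic quadratic differentials. If $S$ is minimally immersed in a hyperbolic three-manifold and inherits the conformal structure $\sigma$, its fundamental forms are
\[
\I=e^{2u}g_\sigma,\qquad \II=\operatorname{Re}\alpha,
\]
where $\alpha\in Q(\sigma)$ and $u$ solves the Gauss equation
\begin{equation}\label{ge}
\Delta u+1-e^{2u}-\|\alpha\|_\sigma^2\,e^{-2u}=0 .
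\end{equation}
Conversely, a solution of \eqref{ge} defines a minimal immersion $\tilde S\to\Hy^3$, equivariant for a representation of $\pi_1(S)$ called its holonomy. The pair $(\I,\II)$ is a \emph{minimal germ}, and we denote by $\Mcal$ the space of minimal germs modulo isotopy.

\begin{theorem}[\cite{Tau04}]\label{taubes}
The space $\Mcal$ is a smooth manifold of dimension $12g-12$, on which the data $(\sigma,\alpha)$ and the holonomy are smooth maps.
\end{theorem}

Each of these two maps takes values in a space of dimension $12g-12$, so each is a candidate for a system of coordinates. The first one fails because \eqref{ge} bifurcates.

\begin{theorem}[\cite{Uhl83, HL12, HLT21}]\label{bif}
Given $\sigma\in T_g(S)$ and $0\ne\alpha\in Q(\sigma)$, there is $\tau_0>0$ such that the Gauss equation with data $(\sigma,t\alpha)$ has at least two solutions for $0<t<\tau_0$, exactly one for $t=\tau_0$, and none for $t>\tau_0$.
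\end{theorem}

The second one fails as well, even for the best behaved representations. By Bers' theorem \cite{Ber60}, for any $X,Y\in T_g(S)$ there is a unique quasi-Fuchsian manifold $QF(X,Y)$ whose two ends have conformal structures $X$ and $Y$ at infinity. It always contains an embedded minimal surface which is a homotopy equivalence \cite{FHS83}, but it may contain many \cite{And83, HW15}. Both maps are injective on the \emph{almost Fuchsian} germs, those with principal curvatures in $(-1,1)$ \cite{Uhl83}. They are local diffeomorphisms only where the Jacobi operator is invertible \cite{Tau04}; see \cite{EMRST26} for recent work on that locus.

We will see that the difficulty goes away if one takes half of the data from the minimal surface and half from infinity. The reason is a general rigidity theorem, which is not special to quasi-Fuchsian manifolds.

\section{Introduction: Main results}

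All three-manifolds are orientable, and closed hyperbolic manifolds are included among the convex cocompact ones. On a boundary, $\II(a,b)=\langle\nabla_a\nu,b\rangle$ and $H=\tr\II$ refer to the outward unit normal $\nu$, so that a Euclidean ball has $H>0$. The scalar curvature is denoted by $R$.

\begin{Def}
A \emph{minimal domain} is a connected three-dimensional submanifold $W$ of a convex cocompact hyperbolic three-manifold $N$, closed as a subset, whose boundary $\partial W$ is a nonempty compact minimal surface.
\end{Def}

If $N$ is cut along any closed, embedded, two-sided minimal surface, then each piece is a minimal domain, either in $N$ or in the double cover dual to the surface.

Adding to $W$ the conformal boundary $\partial_\infty W$ of the ends it contains, we obtain a compact manifold $\overline W$. Its whole boundary $\partial W\sqcup\partial_\infty W$ carries a conformal structure. A \emph{boundary equivalence} between $W$ and $W'$ is a diffeomorphism $\Phi:\overline W\to\overline{W'}$ which sends $\partial W$ onto $\partial W'$ and is conformal on $\partial W\sqcup\partial_\infty W$. Our main result is the following.

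\begin{thx}\label{mainA}
Let $W\subset N$ and $W'\subset N'$ be minimal domains, and let $\Phi$ be a boundary equivalence between them. Then there is an isometry $W\to W'$ which coincides with $\Phi$ on $\partial W$.
\end{thx}

The manifolds $N$ and $N'$ need not be related in any way. The boundary may be disconnected, compressible, and of any Morse index. In the language of \eqref{ge}, once the topology of $W$ and its conformal structure at infinity are fixed, $\sigma$ determines both $\alpha$ and the solution $u$. For instance:

\begin{cor}\label{heeg}
Let $W\subset M$ and $W'\subset M'$ be handlebodies bounded by minimal Heegaard surfaces in closed hyperbolic three-manifolds. If some diffeomorphism $W\to W'$ is conformal on the boundary, then there is an isometry $M\to M'$ sending $W$ to $W'$.
\end{cor}

Thus a closed hyperbolic manifold with a minimal Heegaard surface is determined by a single point of Schottky space.

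Theorem \ref{mainA} comes from an extremal property of minimal domains. To state it, recall (\cite{KS08}) that each end of a convex cocompact manifold with nonelementary fundamental group can be written as $X\times[r_0,\infty)$, with metric
\begin{equation}\label{end}
dr^2+g_X\big((\cosh r\,\Id+e^{-r}B)\,\cdot\,,(\cosh r\,\Id+e^{-r}B)\,\cdot\,\big).
\end{equation}
Here $g_X$ is the hyperbolic metric of the conformal boundary $X$, and $B$ is a trace-free $g_X$-self-adjoint endomorphism field.

We call a Riemannian three-manifold $(W,G)$ with compact boundary \emph{admissible} if, outside a compact set, it is a finite (possibly empty) union of hyperbolic ends of the form \eqref{end}. The compactification $\overline W$, with $e^{-r}$ as a boundary coordinate, and the notion of boundary equivalence still make sense. Let $W_r$ be the compact manifold obtained by truncating the ends at level $r$. The \emph{renormalized volume} is
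\begin{equation}\label{VR}
V_R(W)=V_R(G)=\lim_{r\to\infty}\Big(\Vol(W_r)-2\pi|\chi(\partial_\infty W)|\int_0^r\cosh^2s\,ds\Big).
\end{equation}
The limit exists because the area form of the level $r$ in \eqref{end} is $(\cosh^2r+O(e^{-2r}))\,dA_X$. It is the ordinary volume when $W$ is compact, and the usual renormalized volume when $W$ is a convex cocompact manifold.

\begin{thx}\label{mainB}
Let $W$ be a minimal domain. Let $W'$ be admissible, with $R\ge-6$ in $W'$ and $H\ge0$ on $\partial W'$, and suppose that there is a boundary equivalence $\Phi$ between $W$ and $W'$. Then
\[
V_R(W')\ge V_R(W).
\]
If equality holds, there is an isometry $W\to W'$ which coincides with $\Phi$ on $\partial W$.
\end{thx}

We now return to Uhlenbeck's program. Let $\Ecal\subset\Mcal$ be the set of germs whose holonomy is quasi-Fuchsian and whose immersion descends to an embedding of $S$ in the quasi-Fuchsian manifold. This set is open, it contains the almost Fuchsian germs, and every quasi-Fuchsian manifold arises from it. For a germ in $\Ecal$, the surface divides the manifold into two minimal domains $W^\pm\cong S\times[0,\infty)$ \cite{Wal68}. We let $W^+$ be the one into which the normal defining $\II$ points, and we write $X$ and $Y$ for the conformal structures at infinity of $W^+$ and $W^-$.

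\begin{thx}\label{mainC}
Consider the map
\[
\Psi:\Ecal\to T_g(S)\times T_g(S),\qquad \Psi(\I,\II)=(\sigma,X).
\]
\begin{enumerate}[{\bf (i)}]
\item $\Psi$ is a diffeomorphism onto an open set $\Omega$.
\item If a sequence in $\Omega$ converges to a point of the frontier of $\Omega$, then the conformal structure $Y$ of the opposite end leaves every compact subset of $T_g(S)$.
\end{enumerate}
\end{thx}

So a quasi-Fuchsian manifold with an embedded minimal surface can be followed, uniquely and smoothly, as $(\sigma,X)$ moves, until the opposite end degenerates. This includes the germs at which the Jacobi operator has a kernel, such as the bending points of Theorem \ref{bif} which lie in $\Ecal$. Fixing $\sigma$, we get:

\begin{cor}\label{gauss}
Let $\sigma\in T_g(S)$. Two different solutions $(\alpha,u)$ of \eqref{ge} whose germs lie in $\Ecal$ have different conformal structures $X$. In particular, the map
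\[
\alpha\longmapsto\Big[\,e^{-2u}\,\frac{\bar\alpha}{g_\sigma}\,\Big]\in T_g(S),
\]
given by the indicated Beltrami coefficient on $(S,\sigma)$, is a diffeomorphism from the set of almost Fuchsian $\alpha\in Q(\sigma)$ onto an open subset of $T_g(S)$.
\end{cor}

The unstable solutions of Theorem \ref{bif} were found as mountain pass points. In the new coordinates every embedded minimal surface is a minimizer. For $(\sigma,X)\in\Omega$, let $V(\sigma,X)$ be the renormalized volume of the corresponding domain $W^+$, and let $V_R(X,Y)$ be that of $QF(X,Y)$.

\begin{thx}\label{mainD}
Let $X,Y\in T_g(S)$. For every $\sigma$ such that $(\sigma,X)$ and $(\sigma,Y)$ lie in $\Omega$, we have
\begin{equation}\label{tri}
V(\sigma,X)+V(\sigma,Y)\ge V_R(X,Y).
\end{equation}
The germs in $\Ecal$ with ambient manifold $QF(X,Y)$ correspond bijectively, through their conformal structures, to those $\sigma$ for which equality holds.
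\end{thx}

We close with some comments on earlier work and on the scope of the results.

\begin{rem}
Convex cocompact manifolds are determined by their conformal boundary, by the work of Ahlfors, Bers and Marden (see \cite{Mar74}), and closed ones by their topology, by Mostow's theorem. At finite distance, rigidity is known for smooth strictly convex boundaries in terms of the induced metric \cite{Sch06}, and very recently for the boundary of the convex core \cite{DS26}. A minimal boundary is not convex unless it is totally geodesic, and we prescribe only its conformal class. The pair formed by the conformal class and the mean curvature is the elliptic boundary condition for Einstein metrics found by Anderson \cite{And08}; see also \cite{Wit21}. Theorem \ref{mainA} is a global uniqueness theorem for that problem, for $H=0$ and within the class of minimal domains. We know of no earlier result of this kind.
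\end{rem}

\begin{rem}
The idea of applying Perelman's volume inequality to manifolds glued along minimal surfaces is due to Agol, Storm and Thurston \cite{AST07}. They double a manifold with minimal boundary, and so bound its volume below by a topological invariant. Other recent uses of the inequality, with specially built competitors, are in \cite{Rud26, Via26}. Volume comparison under a scalar curvature bound on noncompact manifolds is studied in \cite{DKM23, JVP25, SCV26}, and we do not regard the smooth comparison of Proposition \ref{local} as the new point. The new point is that two pieces can be glued when their boundaries are only \emph{conformal}, and that a mismatch of either fundamental form then costs a definite amount of volume. This lets us exchange $W$ and $W'$ inside $N$ and $N'$.
\end{rem}

\begin{rem}
We use in an essential way that $W$ is embedded in a complete manifold. We prove nothing about germs with indiscrete holonomy, about surfaces which are not embedded, or about manifolds with cusps or degenerate ends. It would be interesting to have an explicit description of $\Omega$.
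\end{rem}

\subsection*{Plan of the rest of the paper}
In \S2 we introduce an action functional and establish the estimates we need for it. In \S3 we prove a general gluing inequality, Theorem \ref{mainE}. Its equality case is analyzed in \S4, which gives Theorems \ref{mainA} and \ref{mainB}. Theorem \ref{mainC} is proved in \S5 and Theorem \ref{mainD} in \S6.

\section{Elementary estimates}

For a compact Riemannian three-manifold $(D,G)$ and $w\in H^1(D)$, we set
\[
E_G(w;D)=\int_D\big(8|\nabla w|^2+R_Gw^2+2w^6\big)\,dV_G .
\]
No boundary condition is imposed on $w$. Since $E_G(|w|;D)=E_G(w;D)$, we may always take $w\ge0$. We will constantly use the function
\begin{equation}\label{q}
q(w)=2w^6-6w^2+4=2(w^2-1)^2(w^2+2),
\end{equation}
which satisfies $q(w)\ge4(w^2-1)^2\ge4(w-1)^2$ for $w\ge0$.

Let $(W,G)$ be admissible, and fix $r$ so large that $G$ has the form \eqref{end} outside $W_{r-1}$. The \emph{action} of $w\in H^1(W_r)$ is
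\begin{equation}\label{action}
\begin{split}
\Acal_G(w)={}&\int_{W_r}\big(8|\nabla w|^2+(R_G+6)w^2+q(w)\big)\,dV_G\\
&+2\int_{\partial W}H_Gw^2\,dA_G-4V_R(G).
\end{split}
\end{equation}
Equivalently,
\begin{equation}\label{action2}
\Acal_G(w)=E_G(w;W_r)+2\int_{\partial W}H_Gw^2\,dA_G+4\big(\Vol_G(W_r)-V_R(G)\big),
\end{equation}
and the last term does not change if $G$ is modified inside $W_{r-1}$.

\begin{lem}\label{conf}
If $\varphi>0$ is smooth and $\varphi=1$ outside $W_{r-1}$, then $\Acal_{\varphi^4G}(w)=\Acal_G(\varphi w)$.
\end{lem}

\begin{proof}
We have $R_{\varphi^4G}=\varphi^{-5}(-8\Delta\varphi+R_G\varphi)$ and $H_{\varphi^4G}=\varphi^{-3}(4\partial_\nu\varphi+H_G\varphi)$. Insert these in \eqref{action2} and use
\[
\varphi^2|\nabla w|^2-w^2\varphi\Delta\varphi=|\nabla(\varphi w)|^2-\operatorname{div}(w^2\varphi\nabla\varphi).
\]
The divergence cancels the term in $\partial_\nu\varphi$.
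\end{proof}

The next estimate is the source of all our rigidity statements.

\begin{lem}\label{pert}
Let $(W,G)$ be admissible, with $R_G=-6$ and $H_G=0$. Let $U\subset W_{r-1}$ be a smooth compact domain containing $\partial W$. There are $c,C,\varepsilon>0$ such that, for every symmetric tensor $k$ supported in $U$ with $\|k\|_{C^2}\le\varepsilon$, and every $w\ge0$ in $H^1(W_r)$,
\begin{equation}\label{perteq}
\begin{split}
\Acal_{G+k}(w)\ge{}&-4V_R(G)-\int_W\langle\Ric_G+2G,k\rangle\,dV_G-\int_{\partial W}\langle\II_G,k\rangle\,dA_G\\
&+c\|w-1\|^2_{H^1(U)}-C\|k\|^2_{C^2}.
\end{split}
\end{equation}
The constants depend only on $(U,G)$, and are uniform when $G|_U$ varies in a compact family.
\end{lem}

\begin{proof}
By \eqref{action2}, up to a constant independent of $k$, the number $\Acal_{G+k}(1)$ is the Einstein--Hilbert action $\int(R+2)\,dV+2\int_{\partial W}H\,dA$ of $G+k$. The first variation of this action is
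\[
-\int_W\big\langle\Ric-\tfrac12(R+2)G,k\big\rangle\,dV-\int_{\partial W}\langle\II-H\,\I,k\rangle\,dA .
\]
Since $\Acal_G(1)=-4V_R(G)$, Taylor's formula shows that $\Acal_{G+k}(1)$ equals the first line of the right side of \eqref{perteq}, up to $O(\|k\|^2_{C^2})$.

Next, with all quantities computed for $G+k$,
\begin{align*}
\Acal_{G+k}(w)-\Acal_{G+k}(1)={}&\int_{W_r}\big(8|\nabla w|^2+q(w)\big)\,dV\\
&+\int_U(R+6)(w^2-1)\,dV+2\int_{\partial W}H(w^2-1)\,dA .
\end{align*}
Put $y=\|w-1\|_{H^1(U)}$. By \eqref{q} the first integral is at least $3cy^2$, for some $c>0$. As $R+6$ and $H$ are $O(\|k\|_{C^2})$, the trace inequality bounds the other two terms by $C\|k\|_{C^2}(y+y^2)$. For $\varepsilon$ small, the sum is therefore at least $cy^2-C'\|k\|_{C^2}^2$.
\end{proof}

We also need to join metrics, both at infinity and along a surface. For a metric $ds^2+\gamma_s$, let $K_s$ be the curvature of $\gamma_s$, let $\II_s=\frac12\partial_s\gamma_s$, and let $H_s=\tr\II_s$. Then
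\begin{equation}\label{scal}
R=2K_s-2\partial_sH_s-H_s^2-|\II_s|^2 .
\end{equation}

\begin{lem}\label{infty}
Let $B_0,B_1$ be trace-free self-adjoint endomorphism fields on $(X,g_X)$, and let $\beta$ be a fixed smooth function with $\beta=0$ on $(-\infty,0]$ and $\beta=1$ on $[1,\infty)$. In \eqref{end}, replace $B$ by $B_0+\beta(r-\rho)(B_1-B_0)$. Then on $X\times[\rho,\rho+1]$, as $\rho\to\infty$, the resulting metric satisfies
\[
R=-6+O(e^{-4\rho}),\qquad dV=\big(\cosh^2r+O(e^{-2\rho})\big)\,dA_X\,dr .
\]
\end{lem}

\begin{proof}
The metric on the level $r$ is $\cosh^2r\;g_X((\Id+T)\cdot,(\Id+T)\cdot)$, where $T$ is trace-free and is $O(e^{-2\rho})$ together with its derivatives. Hence $\log\det(\Id+T)$ and its derivatives are $O(e^{-4\rho})$, which gives the volume form. The shape operator is $\tanh r\,\Id+P$, with $P=O(e^{-2\rho})$ and $\tr P=\partial_r\log\det(\Id+T)$. So, up to errors $O(e^{-4\rho})$,
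\[
K_r=-\frac1{\cosh^2r},\quad H_r=2\tanh r,\quad \partial_rH_r=\frac2{\cosh^2r},\quad|\II_r|^2=2\tanh^2r .
\]
Now apply \eqref{scal}.
\end{proof}

Let $\Sigma$ be a closed two-sided surface in the interior of a compact manifold $D$. We say that $G$ has a \emph{corner} along $\Sigma$ if it is smooth away from $\Sigma$, and near $\Sigma=\{s=0\}$ it equals $ds^2+\gamma_s$, with $\gamma_s$ continuous and smooth up to $s=0$ from each side. Let $H_\pm$ be the outward mean curvatures of the two sides, and set
\[
E^\Sigma_G(w;D)=E_G(w;D)+2\int_\Sigma(H_++H_-)\,w^2\,dA .
\]
The following is an elementary substitute for the smoothing in \cite{Mia02, AST07}.

\begin{lem}\label{corner}
\begin{enumerate}[{\bf i)}]
\item The number $\inf_wE_G(w;D)$ depends continuously on the smooth metric $G$ in the $C^2$ topology.
\item If $G$ has a corner along $\Sigma$, there are smooth metrics $G_j$, equal to $G$ outside $\{|s|\le1/j\}$, such that $\inf_wE_{G_j}(w;D)\to\inf_wE^\Sigma_G(w;D)$.
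\end{enumerate}
\end{lem}

\begin{proof}
Put $\Ncal(w)=1+\int_D(|\nabla w|^2+w^6)$. By the trace and Young inequalities, $E^\Sigma_G(w;D)\ge c\Ncal(w)-C$, and the same holds for $E_G$ when $G$ is smooth. In both parts it is thus enough to show that the approximating functionals differ from the limiting one by $o(1)\Ncal(w)$. In (i) this is clear.

For (ii), extend the two halves of $\gamma_s$ to smooth families $\gamma_s^\pm$ defined for $s$ of both signs. With $\beta$ as in Lemma \ref{infty}, let $G_j=ds^2+\gamma_s^-+\beta(js)(\gamma_s^+-\gamma_s^-)$ near $\Sigma$. Since $\gamma^+_s-\gamma^-_s=O(|s|)$ with all its tangential derivatives, we have $G_j-G=O(1/j)$, and $K_s$, $\II_s$ are bounded independently of $j$. By \eqref{scal},
\[
R\,dV=\big(2K_s+H_s^2-|\II_s|^2\big)\,dV-2\,\partial_s(H_s\,dA_s)\,ds .
\]
Multiply by $w^2$ and integrate by parts over $\{|s|\le2/j\}$. The terms on $\{|s|=2/j\}$ are the same for $G_j$ and $G$. For $G$ there is an additional term $-2\int_\Sigma(H_++H_-)w^2$, which cancels the surface term of $E_G^\Sigma$. Hence
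\[
|E_{G_j}(w;D)-E^\Sigma_G(w;D)|\le\frac Cj\,\Ncal(w)+C\int_{\{|s|\le2/j\}}\big(w^2+|w||\nabla w|\big).
\]
By H\"older's inequality, the right side is $O(j^{-1/3})\Ncal(w)$.
\end{proof}

\section{Cut-and-paste Analysis}

\subsection{Local comparison}
We rely on three known results.

\begin{theorem}[\cite{Per02, Per03}; see \cite{AST07}]\label{perel}
If $(M,h)$ is a closed hyperbolic three-manifold and $G$ is a smooth metric on $M$ with $R_G\ge-6$, then $\Vol_G(M)\ge\Vol_h(M)$.
\end{theorem}

\begin{theorem}[\cite{Bro86}]\label{brooks}
A convex cocompact Kleinian group has arbitrarily small quasiconformal deformations which are subgroups of cocompact discrete groups of isometries of $\Hy^3$.
\end{theorem}

\begin{theorem}[\cite{Ago13, Sco78}]\label{lerf}
Let $\hat N\to M_0$ be a covering of a closed hyperbolic three-manifold, with $\pi_1(\hat N)$ finitely generated. Then every compact subset of $\hat N$ embeds in some intermediate covering $M$ which is finite over $M_0$.
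\end{theorem}

\begin{pro}\label{local}
Let $(N,h)$ be convex cocompact and $D\subset N$ a smooth compact domain. Let $G$ be a metric on $D$ which equals $h$ near $\partial D$, and which is smooth or has a corner along a surface $\Sigma$. Then
\begin{equation}\label{localeq}
\inf_{w\in H^1(D)}E^\Sigma_G(w;D)\le-4\Vol_h(D).
\end{equation}
\end{pro}

\begin{proof}
By Lemma \ref{corner}(ii), we may suppose that $G$ is smooth.

Assume first that $N$ is closed, and extend $G$ by $h$. Theorem \ref{perel} and scaling show that $N$ has no metric with $R\ge0$. By the solution of the Yamabe problem, there is then a smooth $w>0$ such that $w^4G$ has scalar curvature $-6$. Therefore
\[
E_G(w;N)=\int_N(R_{w^4G}+2)\,dV_{w^4G}=-4\Vol_{w^4G}(N)\le-4\Vol_h(N).
\]
On $N\setminus D$ the integrand of $E_G$ is $8|\nabla w|^2+q(w)-4\ge-4$. Hence $E_G(w;D)\le-4\Vol_h(D)$, for this smooth positive $w$.

Now let $N=\Hy^3/\Gamma$ be noncompact. Let $\Gamma_j$ be deformations given by Theorem \ref{brooks}, with dilatation tending to $1$, and let $N_j=\Hy^3/\Gamma_j$. These manifolds converge geometrically to $N$ (\cite{Mar74, CEG87}). So there are embeddings $D\to N_j$ which pull back the hyperbolic metrics to metrics $h_j\to h$ in $C^\infty(D)$. For $j$ large, $G_j=G+h_j-h$ is a metric on $D$ which equals $h_j$ near $\partial D$.

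By Selberg's lemma, the cocompact group containing $\Gamma_j$ has a torsion-free, orientation-preserving subgroup $\Lambda_j$ of finite index. The manifold $\hat N_j=\Hy^3/(\Gamma_j\cap\Lambda_j)$ covers $N_j$ with some finite degree $n$, and it also covers the closed manifold $\Hy^3/\Lambda_j$. By Theorem \ref{lerf}, the preimage $\hat D$ of $D$ in $\hat N_j$, with the lift of $h_j$, embeds isometrically in a closed hyperbolic manifold. The first case gives a smooth $w>0$ on $\hat D$ with
\[
E_{G_j}(w;\hat D)\le-4n\Vol_{h_j}(D).
\]
Define $\bar w>0$ on $D$ by letting $\bar w^2$ be the average of $w^2$ over the fibers. By the Cauchy--Schwarz and Jensen inequalities, $|\nabla\bar w|^2$ and $\bar w^6$ are at most the averages of $|\nabla w|^2$ and $w^6$. Thus $E_{G_j}(\bar w;D)\le-4\Vol_{h_j}(D)$. Letting $j\to\infty$ and using Lemma \ref{corner}(i), we obtain \eqref{localeq}.
\end{proof}

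\subsection{General gluing}
The following setting is used in the rest of the paper.

\begin{Def}\label{pair}
Let $(N,h)$ be convex cocompact, with nonelementary fundamental group. Suppose that a closed surface $\Sigma$, not necessarily minimal or connected, divides $N$ into two closed domains $A_+$ and $A_-$ with $\partial A_\pm=\Sigma$. A \emph{competing pair} consists of admissible metrics $G_\pm$ on $A_\pm$, with the same compactifications and conformal structures at infinity as $h$, whose induced metrics $\I_\pm$ on $\Sigma$ are conformal to each other.
\end{Def}

\begin{thx}\label{mainE}
For every competing pair and every sufficiently large $r$,
\begin{equation}\label{glue}
\inf\big\{\Acal_{G_+}(w_+)+\Acal_{G_-}(w_-)\big\}\le-4V_R(N).
\end{equation}
The infimum is over nonnegative functions $w_\pm\in H^1((A_\pm)_r)$ whose traces satisfy $w_+^4\I_+=w_-^4\I_-$ on $\Sigma$.
\end{thx}

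\begin{proof}
Write $\I_+=\varphi^4\I_-$, and extend $\varphi$ to a positive function on $A_-$ which equals $1$ outside $(A_-)_{r-1}$. By Lemma \ref{conf}, replacing $G_-$ with $\varphi^4G_-$ does not change the infimum. So we may assume that $\I_+=\I_-$.

The infimum is also unchanged if we pull back $G_\pm$ by diffeomorphisms of $\overline{A_\pm}$ which fix the boundary pointwise. By the uniqueness of collars, we may thus assume two more things. First, a fixed bicollar of $\Sigma$ gives normal coordinates for both $G_+$ and $G_-$, so that they form a metric $G$ on $N$ with a corner along $\Sigma$. Second, far out in the ends, $G$ and $h$ have the form \eqref{end} in the same coordinates and with the same $g_X$. They differ there only by their tensors $B$.

Let $D=(A_+)_r\cup(A_-)_r$. If $N$ is closed, then $D=N$ and \eqref{glue} is Proposition \ref{local}. Otherwise, for $\rho$ large, let $G^\rho$ be the metric which equals $G$ on $N_\rho$, equals $h$ outside $N_{\rho+1}$, and interpolates between them as in Lemma \ref{infty}. By that lemma and \eqref{VR},
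\begin{equation}\label{vol}
\Vol_{G^\rho}(N_{\rho+2})-\Vol_h(N_{\rho+2})\to V_R(G_+)+V_R(G_-)-V_R(N).
\end{equation}
Proposition \ref{local}, applied to $N_{\rho+2}$, gives $w=w_\rho\ge0$ such that
\begin{equation}\label{test}
\begin{split}
\int_{N_{\rho+2}}\big(8|\nabla w|^2+(R_{G^\rho}+6)w^2+q(w)\big)\,dV_{G^\rho}+2\int_\Sigma(H_++H_-)w^2\,dA\\
\le4\Vol_{G^\rho}(N_{\rho+2})-4\Vol_h(N_{\rho+2})+\frac1\rho .
\end{split}
\end{equation}

Outside $D$ the integrand is nonnegative, except possibly on $N_{\rho+1}\setminus N_\rho$. There $|R_{G^\rho}+6|\le\epsilon$ with $\epsilon=O(e^{-4\rho})$, and
\[
(R_{G^\rho}+6)w^2+q(w)\ge-\epsilon-\epsilon|w^2-1|+4(w^2-1)^2\ge-\epsilon-\frac{\epsilon^2}{16}.
\]
This region has volume $O(e^{2\rho})$. So \eqref{test} remains true, up to an error $O(e^{-2\rho})$, if the first integral is taken over $D$ only. Let $w_\pm$ be the restrictions of $w$ to $(A_\pm)_r$. By \eqref{action} and \eqref{vol}, we get $\Acal_{G_+}(w_+)+\Acal_{G_-}(w_-)\le-4V_R(N)+o(1)$ as $\rho\to\infty$.
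\end{proof}

\section{Proof of Theorems \ref{mainA} and \ref{mainB}}

\subsection{The case of equality}

\begin{pro}\label{equal}
Let $G_\pm$ be a competing pair with $R_{G_\pm}\ge-6$ and $H_\pm\ge0$. Then
\begin{equation}\label{sum}
V_R(G_+)+V_R(G_-)\ge V_R(N).
\end{equation}
Suppose that equality holds. Then $G_\pm$ are hyperbolic, and on $\Sigma$ we have
\[
\I_+=\I_-,\qquad\II_++\II_-=0,\qquad H_\pm=0 .
\]
When $G_\pm$ are joined using normal coordinates, they form a smooth hyperbolic metric $G$ on $N$, and there is an orientation-preserving isometry $\Theta:(N,h)\to(N,G)$ homotopic to the identity.
\end{pro}

\begin{proof}
The integrands in \eqref{action} are nonnegative, so $\Acal_{G_\pm}\ge-4V_R(G_\pm)$. Hence \eqref{sum} follows from \eqref{glue}.

Assume equality, and take a minimizing sequence $(w_+^j,w_-^j)$ in \eqref{glue}. Along it, every integral in \eqref{action} tends to $0$. By \eqref{q}, $w_\pm^j\to1$ in $H^1$, and the traces converge in $L^2(\Sigma)$. Passing to the limit in the constraint gives $\I_+=\I_-$. Passing to the limit in the remaining integrals gives $R_{G_\pm}=-6$ and $H_\pm=0$.

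Let $k_\pm$ be compactly supported symmetric tensors on $A_\pm$ which have the same restriction $\kappa$ to $T\Sigma$. For small $t$, the metrics $G_\pm+tk_\pm$ form a competing pair. We take $r$ large, and apply Theorem \ref{mainE} to this pair and Lemma \ref{pert} to each side. We obtain
\[
-4V_R(N)\ge-4V_R(G_+)-4V_R(G_-)-tL-Ct^2,
\]
where
\[
L=\sum_\pm\int_{A_\pm}\langle\Ric_{G_\pm}+2G_\pm,k_\pm\rangle\,dV+\int_\Sigma\langle\II_++\II_-,\kappa\rangle\,dA .
\]
The volumes cancel and $t$ can have either sign, so $L=0$. Since $k_\pm$ are otherwise arbitrary, $\Ric_{G_\pm}=-2G_\pm$ and $\II_++\II_-=0$. In dimension three, the first equation says that $G_\pm$ are hyperbolic.

In normal coordinates along a surface with shape operator $P$, a hyperbolic metric is
\[
ds^2+\I\big((\cosh s\,\Id+\sinh s\,P)\,\cdot\,,(\cosh s\,\Id+\sinh s\,P)\,\cdot\,\big).
\]
So the two metrics join to form a smooth hyperbolic metric $G$. It is complete and convex cocompact, and the identity $(N,h)\to(N,G)$ extends to a diffeomorphism of the compactifications which is conformal at infinity. The isometry $\Theta$ now exists by Marden's isomorphism theorem \cite{Mar74}, or by Mostow's theorem if $N$ is closed.
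\end{proof}

\subsection{Rigidity of minimal domains}

\begin{proof}[Proof of Theorem \ref{mainB}]
Let $W\subset(N,h)$ and $\Sigma=\partial W$. We first observe that for each component $\Sigma_0$ of $\Sigma$, the image $\Gamma_0$ of $\pi_1(\Sigma_0)$ in $\pi_1(N)$ is nonelementary. Otherwise $\Gamma_0$ preserves a geodesic $\ell$, and $\Sigma_0$ lifts to a closed minimal surface in $\Hy^3/\Gamma_0$. On that surface $\cosh\operatorname{dist}(\cdot,\ell)$ is strictly subharmonic, which is absurd.

Let $A_+=W$, and let $A_-$ be the closure of $N\setminus W$. Let $G_+$ be the pullback of the metric of $W'$ by $\Phi$, and let $G_-=h$. This is a competing pair, and $H_-=0$ because $\Sigma$ is minimal. Since $V_R(N)=V_R(W)+V_R(G_-)$, inequality \eqref{sum} reads $V_R(W')\ge V_R(W)$.

Suppose that equality holds. After an isotopy of $\Phi$ fixing the boundary, so that it matches the normal coordinates, Proposition \ref{equal} provides $G$ and $\Theta$, with $G=h$ on $A_-$. We claim that $\Theta$ is the identity on $A_-$.

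Lift $\Theta$ to a map $\tilde\Theta$ of $\tilde N=\Hy^3$ which commutes with the deck group. Let $\tilde A$ be a component of the preimage of $A_-$. As $G=h$ on $\tilde A$, the restriction of $\tilde\Theta^{-1}$ to $\tilde A$ preserves $h$. It therefore extends to an orientation-preserving isometry of $(\Hy^3,h)$, which commutes with the stabilizer of $\tilde A$. That stabilizer contains a conjugate of one of the groups $\Gamma_0$, so its centralizer is trivial. This proves the claim.

It follows that $\Theta(W)=W$, and $\Phi\circ\Theta$ is an isometry $W\to W'$ equal to $\Phi$ on $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainA}]
Theorem \ref{mainB}, applied in $N$, gives $V_R(W')\ge V_R(W)$. Applied in $N'$ with $\Phi^{-1}$, it gives $V_R(W)\ge V_R(W')$. So we are in the case of equality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{heeg}]
By Theorem \ref{mainA} there is an isometry $W\to W'$. Thus an isometry of $\Hy^3$ carries the developing map and holonomy of $W$ to those of $W'$. The fundamental group of a Heegaard handlebody surjects onto that of the closed manifold, so the images of the two holonomies are the deck groups of $M$ and $M'$. Hence this isometry descends to an isometry $M\to M'$ which extends the given one.
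\end{proof}

\section{Cut-and-paste analysis: applications to quasi-Fuchsian manifolds}

We prove Theorem \ref{mainC} in three steps. The map $\Psi$ is smooth, by Theorem \ref{taubes} and the smoothness of Bers' coordinates.

\subsection{Injectivity}
Suppose that two germs in $\Ecal$ have the same $(\sigma,X)$. Their domains $W^+$ are products, and homotopic diffeomorphisms of $S$ are isotopic. So there is a boundary equivalence between these domains which respects the markings. By Theorem \ref{mainA}, its restriction to the minimal surface extends to an isometry, and therefore preserves both $\I$ and $\II$. The two germs are the same point of $\Mcal$.

\subsection{Absence of bifurcation}
As $\dim\Ecal=2\dim T_g(S)$, part (i) of Theorem \ref{mainC} follows from injectivity and the next result.

\begin{pro}
The differential of $\Psi$ is injective at every point of $\Ecal$.
\end{pro}

\begin{proof}
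Let $(\I_t,\II_t)$ be a smooth path in $\Ecal$, with data $\sigma_t,X_t,Y_t$ and domains $W_t^\pm$. A dot denotes the derivative at $t=0$. We assume that $\dot\sigma=0$ and $\dot X=0$. After composing with a smooth family of diffeomorphisms of $S$, we can write
\[
\I_t=e^{2v_t}(\I_0+\gamma_t),\qquad v_0=0,\qquad\gamma_t=O(t^2)\ \text{ in }C^2 .
\]
We must show that $\dot v=0$ and $\dot\II=0$.

For symmetric tensors $a,b$ on $S$, let $(a,b)_t$ be their $L^2$ product for the metric $\I_t$. In dimension two, $(a,e^{2v_t}b)_t$ is the $L^2$ product of $a$ and $b$ for the metric $\I_0+\gamma_t$. Hence
\begin{equation}\label{prod}
(\II_t,e^{2v_t}b)_t=(\II_t,b)_0+O(t^2\|b\|_{C^0}).
\end{equation}

For small $t$, the surfaces have embedded normal collars of a fixed width, whose metrics depend smoothly on $t$. Given a small symmetric tensor $\kappa$ on $S$, extend it to the collar in $W_t^\pm$ with a fixed cutoff in the normal coordinate, and add it to the hyperbolic metric. Call the resulting metric $G_t^\pm[\kappa]$. It induces $\I_t+\kappa$ on $S$. The outward second fundamental form of $W_t^\pm$ is $\mp\II_t$, so Lemma \ref{pert} and the trace inequality give
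\begin{equation}\label{half}
\Acal_{G_t^\pm[\kappa]}(w)\ge-4V_R(W_t^\pm)\pm(\II_t,\kappa)_t+c\|w-1\|_{L^2(S)}^2-C\|\kappa\|_{C^2}^2,
\end{equation}
with $c,C>0$ independent of $t$. We now exchange halves in two ways.

Fix a symmetric tensor $\eta$ on $S$. The metrics
\[
G_0^+[t\eta]\qquad\text{and}\qquad G_t^-\big[e^{2v_t}(t\eta-\gamma_t)\big]
\]
induce $\I_0+t\eta$ and $e^{2v_t}(\I_0+t\eta)$ on $S$. Transported by diffeomorphisms respecting the markings, they form a competing pair in $QF(X_0,Y_t)$. The constraint in Theorem \ref{mainE} is $w_+=e^{v_t/2}w_-$ on $S$. It implies
\[
|e^{v_t/2}-1|\le|w_+-1|+e^{v_t/2}|w_--1|,
\]
so that $\|w_+-1\|^2_{L^2(S)}+\|w_--1\|^2_{L^2(S)}\ge c't^2\|\dot v\|_{L^2}^2-O(|t|^3)$ for some $c'>0$. By \eqref{prod}, the linear terms in \eqref{half} add up to
\[
t(\II_0,\eta)_0-(\II_t,t\eta-\gamma_t)_0+O(|t|^3)=-t^2(\dot\II,\eta)_0+(\II_0,\gamma_t)_0+O(|t|^3).
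\]
Theorem \ref{mainE} therefore gives, with new constants $c,C>0$ independent of $\eta$,
\begin{equation}\label{swap1}
\begin{split}
-4V_R(X_0,Y_t)\ge{}&-4V_R(W_0^+)-4V_R(W_t^-)+(\II_0,\gamma_t)_0\\
&+t^2\big(c\|\dot v\|^2_{L^2}-(\dot\II,\eta)_0-C\|\eta\|^2_{C^2}\big)-O(|t|^3).
\end{split}
\end{equation}
In the same way, $G_t^+[-e^{2v_t}\gamma_t]$ and $G_0^-[0]$ form a competing pair in $QF(X_t,Y_0)$, and
\begin{equation}\label{swap2}
-4V_R(X_t,Y_0)\ge-4V_R(W_t^+)-4V_R(W_0^-)-(\II_0,\gamma_t)_0-O(|t|^3).
\end{equation}

Add \eqref{swap1} and \eqref{swap2}. The terms in $\gamma_t$ cancel, and $V_R(W_t^+)+V_R(W_t^-)=V_R(X_t,Y_t)$. We find
\begin{align*}
&t^2\big(c\|\dot v\|^2_{L^2}-(\dot\II,\eta)_0-C\|\eta\|^2_{C^2}\big)\\
&\qquad\le4\big(V_R(X_t,Y_t)-V_R(X_0,Y_t)-V_R(X_t,Y_0)+V_R(X_0,Y_0)\big)+O(|t|^3).
\end{align*}
The renormalized volume is a smooth function on $T_g(S)\times T_g(S)$ \cite{KS08}. In local coordinates $X_t-X_0=O(t^2)$ and $Y_t-Y_0=O(|t|)$, so the mixed difference on the right is $O(|t|^3)$. Consequently
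\[
c\|\dot v\|^2_{L^2}-(\dot\II,\eta)_0\le C\|\eta\|_{C^2}^2\qquad\text{for every }\eta .
\]
Taking $\eta=0$ gives $\dot v=0$. Taking $\eta=-\epsilon\,\dot\II$ and letting $\epsilon\searrow0$ gives $\dot\II=0$.
\end{proof}

\subsection{The frontier}
For part (ii), it is enough to show that if $\sigma_n$, $X_n$ and $Y_n$ all converge, then the corresponding germs in $\Ecal$ subconverge in $\Ecal$.

The surfaces lie in the convex cores of a convergent sequence of quasi-Fuchsian manifolds, where the injectivity radius is bounded below. Their areas are at most $4\pi(g-1)$, as one sees by integrating \eqref{ge}. Their lifts to $\Hy^3$ are properly embedded planes, so by the convex hull property they meet balls in unions of discs. The curvature estimate of Schoen and Simon for embedded minimal discs of bounded area \cite{SS83} then bounds the principal curvatures $\lambda_n=\|\alpha_n\|_{\sigma_n}e^{-2u_n}$ uniformly.

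Equation \eqref{ge} reads $\Delta u_n+1=e^{2u_n}(1+\lambda_n^2)$. The maximum principle bounds $u_n$ from both sides, and hence $\alpha_n$ is bounded. By elliptic estimates, a subsequence converges in $\Mcal$. The limit is a minimal immersion in a quasi-Fuchsian manifold, and it is a smooth limit of embeddings. Its sheets cannot cross, so by the maximum principle they coincide wherever they meet. It is therefore a covering of an embedded surface. Being a homotopy equivalence, it is an embedding. This completes the proof of Theorem \ref{mainC}. \qed

\begin{proof}[Proof of Corollary \ref{gauss}]
By Theorem \ref{mainC}, the germs in $\Ecal$ with conformal structure $\sigma$ form a manifold, which $X$ maps diffeomorphically onto an open subset of $T_g(S)$. The almost Fuchsian ones form an open subset of this manifold, on which $\alpha$ is a global coordinate \cite{Uhl83}. For such a germ, with shape operator $P$, the equidistant surfaces foliate $W^+$. Their conformal structures converge to that of $\I((\Id+P)\cdot,(\Id+P)\cdot)$, whose Beltrami coefficient is $e^{-2u}\bar\alpha/g_\sigma$.
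\end{proof}

\section{Minimizing over conformal structures}

\begin{proof}[Proof of Theorem \ref{mainD}]
The involution $(\I,\II)\mapsto(\I,-\II)$ of $\Ecal$ exchanges the two domains $W^\pm$ and the two structures $X,Y$. So for every germ in $\Ecal$, both $(\sigma,X)$ and $(\sigma,Y)$ lie in $\Omega$, and $V_R(W^-)=V(\sigma,Y)$. By additivity of the renormalized volume, equality holds in \eqref{tri} for such a germ. By Theorem \ref{mainC}, different germs with ambient manifold $QF(X,Y)$ have different conformal structures $\sigma$.

Now let $\sigma$ be any point with $(\sigma,X),(\sigma,Y)\in\Omega$. The two minimal domains with these data form a competing pair in $QF(X,Y)$, with $R=-6$ and $H=0$. Then \eqref{tri} is inequality \eqref{sum}. If equality holds, Proposition \ref{equal} shows that the two domains fit together into a manifold isometric to $QF(X,Y)$, compatibly with the markings. Their common boundary is an embedded minimal surface with conformal structure $\sigma$.
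\end{proof}

\end{document}
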